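\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algo}{Algorithm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sample}{\textsf{Sample}}
\newcommand{\Reject}{\textsf{Reject}}
\newcommand{\Race}{\textsf{Race}}

\title{Perfect sampling at the speed of coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{perfect sampling, coupling, Bernoulli factory, graph coloring}

\begin{document}

\begin{abstract}
Suppose that a Markov chain mixes uniformly in $T$ steps and that two copies of it can be coupled to meet within $T$ steps. We show that its stationary distribution can then be sampled exactly in $O(T)$ expected steps. No monotonicity, bounding chain, reversibility or locality is needed. Without the coupling, a further factor $\log|\Omega|$ is unavoidable in the query model. This separates perfect from approximate sampling and shows that the known general reduction is optimal. As applications, we obtain perfect samplers with time near-linear in the number of sites under Dobrushin's condition, and for colorings with $(11/6+\eps)\Delta$ colors, on graphs of any maximum degree $\Delta$.
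\end{abstract}

\maketitle

\section{Introduction}

Markov chains are the standard tool for sampling from a distribution $\mu$ on an exponentially large set $\Omega$, such as the Gibbs distribution of a spin system on $n$ sites. After any fixed number of steps the output is in general slightly biased. A \emph{perfect} sampler has a random running time, and its output has law exactly $\mu$. This paper is about the cost of removing the bias.

Both kinds of sampler often come from couplings, but they ask for different things. To bound a mixing time it suffices to make \emph{two} copies of the chain meet. Coupling from the past (CFTP)~\cite{PW} needs the copies started from \emph{all} states to meet. It also needs a certificate that they have met, which usually comes from monotonicity or from a bounding chain~\cite{Hub04}. Proper $q$-colorings show how large the difference can be. Couplings of two copies give rapid mixing for $q>2\Delta$~\cite{Jer} and for $q>11\Delta/6$~\cite{Vig}. Bounding chains have only recently reached $q>(2.5+o(1))\Delta$, and contractive bounding chains cannot go further~\cite{DLYZ}.

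Feng, Guo and Yin~\cite{FGY} closed this gap for spin systems on lattices, where they obtained a linear-time perfect sampler from strong spatial mixing. They asked for perfect samplers that match approximate ones in general. G\"obel, Liu, Manurangsi and Pappik~\cite{GLMP} have since answered this up to polynomial factors. They turn a chain with absolute spectral gap $\gamma$ into a perfect sampler that takes $O(\gamma^{-1}\log(1/\mu_{\min}))$ steps. The logarithm is typically of order at least $n$, so a chain that mixes in $O(n\log n)$ steps yields a quadratic algorithm. We show that a coupling of two copies removes this loss.

\begin{theorem}[informal]\label{thm:informal}
Suppose that after $T$ steps a Markov chain is pointwise within a factor $1\pm1/3$ of $\mu$, and that two copies of it can be coupled to meet within $T$ steps with probability $3/4$. Then there is a perfect sampler for $\mu$ that simulates $O(T)$ steps of the chain and of the coupling in expectation.
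\end{theorem}

The sampler treats the chain and the coupling as black boxes. It never evaluates a weight or a transition probability. The coupling need not be contractive or Markovian. The formal statements are Theorem~\ref{thm:main} and Corollary~\ref{cor:uniform}.

The coupling cannot be dispensed with.

\begin{theorem}[informal]\label{thm:informal-lower}
There are symmetric chains on $\Omega$ that are pointwise within a factor $1\pm\eta$ of uniform after $O(\log(1/\eta))$ steps, for every $\eta>0$, but for which every perfect sampler needs $\Omega(\log|\Omega|)$ queries in expectation.
\end{theorem}

Theorem~\ref{thm:lower} gives this for a whole range of spectral gaps and matches the upper bound of~\cite{GLMP}. So perfect sampling is strictly harder than approximate sampling for black-box chains.

For the usual path couplings~\cite{BD} of local chains, the pointwise hypothesis need not be checked. A weaker form of it suffices, and we derive that form from contraction at the cost of one logarithmic factor (Theorem~\ref{thm:contractive}).

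\begin{corollary}[informal]
Under Dobrushin's condition, with bounded marginals, there is a perfect sampler that makes $O(n\log n)$ single-site updates, whatever the interaction graph. Colorings can be sampled perfectly in expected time $O(n\Delta\log^2n)$ with $\lceil(2+\eps)\Delta\rceil$ colors, and $O(n\Delta^3\log^2n)$ with $\lceil(11/6+\eps)\Delta\rceil$ colors.
\end{corollary}

\subsection{Algorithm overview}
We describe the simplest case. Let $P$ be the chain, let $Q=P^T$, and fix a state $x_0$. Let $F\colon\Omega\to\Omega$ be the random map obtained by running $T$ steps with the same random choices from every state. Given $F$, let $b$ be the law of $F(W)$ for $W\sim Q(x_0,\cdot)$, and let $a_y$ be the law of $F(W)$ for $W\sim Q(y,\cdot)$. Uniform mixing gives $b\le 2a_y$ for every $y$ and every $F$. So we can split
\begin{equation}\label{eq:split}
a_y(z)=\tfrac16\,b(z)^2+\Big(a_y(z)-\tfrac16\,b(z)^2\Big)
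\end{equation}
into two nonnegative parts. If $y\sim\mu$, then a sample from $a_y$ has law $\mu$ after averaging over $F$. The first part of~\eqref{eq:split} does not involve $y$. This suggests the following procedure.
\begin{enumerate}
\item Draw $F$ and two samples from $b$. If they agree, return their value with probability $1/6$.
\item Otherwise obtain one perfect sample $y$ by a recursive call.
\item Return a sample from the second part of~\eqref{eq:split}, normalized.
\end{enumerate}
The first step succeeds with constant probability because two copies meet. So the recursion has constant expected depth.

The last step is done by rejection from $a_y$. It needs a coin with bias $b(z)^2/(6a_y(z))$, although we know neither $a_y(z)$ nor $b(z)$. A coin with bias proportional to $b(z)/a_y(z)$ can be built from samples, but it takes about $1/a_y(z)$ of them, since we must wait for $z$ to appear again. Averaged over $z\sim a_y$, this cost is the size of the image of $F$. That is the quantity which CFTP must bring down to one, and it may be huge even when two typical copies meet.

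This is the reason for the square in~\eqref{eq:split}. We first toss a cheap coin with bias $b(z)$, and toss the expensive one only on heads. The expected cost becomes
\[
\sum_z a_y(z)\cdot b(z)\cdot\frac1{a_y(z)}\le1 .
\]
The rare points in the image of $F$ no longer matter.

The general algorithm uses $b^{k+1}$ in place of $b^2$. It then needs only $b^k\le2a_y$, which is much weaker than uniform mixing when $k$ is large.

\subsection{Related work and open problems}
Splitting a kernel into a part that forgets the current state and a remainder is the idea of the multigamma coupler of Murdoch and Green~\cite{MG}. Bernoulli factories were introduced for exact simulation in~\cite{AGT,KO}. The closest precursor of our algorithm is due to Lee, Doucet and \L atuszy\'nski~\cite{LDL}. They use a factory to sample the remainder when the kernel moves to one fixed state with probability at least a known $\beta$, at cost $O(1/\beta)$. For a spin system $\beta$ is exponentially small. In our algorithm the common part of the kernel is random, is located by the coupling, and has constant mass. We use the linear factory of Huber~\cite{Hub16} and the Bernoulli race of~\cite{DHKN}.

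Couplings of two copies are known to give unbiased \emph{estimators}~\cite{GR,JOA}. These use signed weights and do not produce samples. The reduction in~\cite{GLMP}, which extends~\cite{JVV}, removes the bias by brute force on an exponentially unlikely event. This is the source of its factor $\log(1/\mu_{\min})$. The linear-time samplers of~\cite{FGY,AJ} need correlations to decay faster than neighborhoods grow, and their cost is exponential in the size of a ball.

Our mixing condition has the form of Wang's Harnack inequality~\cite{Wang}. Proving such inequalities by coupling goes back to~\cite{ATW}, and Zhou~\cite{Zhou} recently proved a log-Harnack inequality under nonnegative Ollivier curvature. The exponential moment bound in our derivation is a drift argument in the style of Hajek~\cite{Haj}.

Several questions remain. Unlike the sampler of~\cite{FGY}, ours is not claimed to be interruptible, and its correctness rests on a mixing bound known in advance. Many chains are known to mix rapidly without any known efficient coupling, for example the basis-exchange walk on a matroid. Our lower bound concerns black boxes and says nothing about these. Finally, colorings can be sampled approximately with fewer than $11\Delta/6$ colors~\cite{CDMPP,CV,Yang}, and hence perfectly in polynomial time by~\cite{GLMP}. We do not obtain near-linear time in that range.

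\section{Our results}

\subsection{Model and definitions}
Throughout, $\Omega$ is finite and $\mu$ is a distribution on $\Omega$. A \emph{kernel} is a stochastic matrix $Q$ on $\Omega$, and $Qf(x)=\sum_zQ(x,z)f(z)$. A \emph{call} to $Q$ at $x$ returns an independent sample from $Q(x,\cdot)$. Arithmetic operations and tosses of coins with known bias have unit cost.

\begin{condition}[Harnack condition with exponent $k$]\label{cond:H}
The kernel $Q$ satisfies $\mu Q=\mu$. There are a known state $x_0$ and a known integer $k\ge1$ such that
\[
\big(Qf(x_0)\big)^k\le 2\,Qf(y)\qquad\text{for all }y\in\Omega\text{ and all }f\colon\Omega\to[0,1].
\]
\end{condition}

\begin{definition}[coupler]\label{def:coupler}
A \emph{coupler} is a family of kernels $K_\omega$, indexed by a random seed $\omega$, such that $\mu\,\E[K_\omega]=\mu$. Given $Q$, $x_0$ and $k$, define the distributions
\[
b_\omega=Q(x_0,\cdot)K_\omega,\qquad a_{\omega,y}=Q(y,\cdot)K_\omega .
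\]
The \emph{collision probability} is $p=\E\sum_z b_\omega(z)^{k+1}$.
\end{definition}

Thus $p$ is the probability that $k+1$ independent samples from $Q(x_0,\cdot)$ all agree after each is passed through $K_\omega$ with a common seed.

Couplers arise from couplings as follows. Let $\mu P=\mu$, and let $\omega$ be the record of a run $X_0=x_0,X_1,\dots,X_T$ of $P$, including the random choices made. A \emph{coupling of length $T$} is a randomized procedure that takes $\omega$ and a state $y$ and returns a state $Y$. We require that for every $y$ the law of $Y$, averaged over $\omega$, is $P^T(y,\cdot)$. The procedure may inspect the whole record. It \emph{fails with probability at most $\eta$} if $\Pr[Y\ne X_T]\le\eta$ for every $y$. Let $K_\omega(y,\cdot)$ be the law of $Y$ given $\omega$. This is a coupler, and a union bound gives
\begin{equation}\label{eq:union}
p\ge1-(k+1)\eta .
\end{equation}

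A coupling is \emph{Markovian} if it applies one rule at every step. The rule takes $x$, $y$ and the record of a step $x\to X$, and returns $Y$ whose law, averaged over that step, is $P(y,\cdot)$.

\subsection{Main results}

\begin{theorem}[main theorem]\label{thm:main}
Let $Q$ satisfy Condition~\ref{cond:H}, and let $(K_\omega)$ be a coupler with $p>0$. Then Algorithm~\ref{alg:sample} halts almost surely and its output has law $\mu$. In expectation it draws $6/p$ seeds and makes $O(k/p)$ calls to $Q$ and to the kernels $K_\omega$.

Suppose further that each of the following takes expected time at most $\tau$: drawing a seed, comparing two states, calling $Q$ at a fixed state, and calling $K_\omega$ at a fixed state with a random seed. Then the expected running time is $O(k\tau/p)$.
\end{theorem}

The algorithm does not need to know $p$. Conversely, a perfect sampler is itself a coupler with $p=1$, since it can ignore its input. So when Condition~\ref{cond:H} holds with $k=O(1)$, finding a fast perfect sampler is equivalent to finding a fast coupler with constant collision probability.

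\begin{corollary}\label{cor:uniform}
Let $\mu P=\mu$, and suppose that $|P^{T}(x,z)/\mu(z)-1|\le1/3$ for all $x,z$ and a known $T$. Suppose that $P$ has a coupling of length $T'$ that fails with probability at most $1/4$. Then $\mu$ can be sampled perfectly with $O(T+T')$ steps of $P$ and $O(1)$ runs of the coupling in expectation.
\end{corollary}

\begin{proof}
For $Q=P^T$ we have $Q(x_0,\cdot)\le\frac43\mu\le2Q(y,\cdot)$. So Condition~\ref{cond:H} holds with $k=1$, and $p\ge1/2$ by~\eqref{eq:union}.
\end{proof}

Pointwise bounds of this kind are what log-Sobolev inequalities provide~\cite{DSC}. Our second result needs no such input. It assumes contraction and a mild regularity property.

\begin{condition}[contraction]\label{cond:C}
The chain $P$ satisfies $\mu P=\mu$, and $d$ is an integer-valued metric on $\Omega$ bounded by $D\ge1$. There are known parameters $\kappa\in(0,1]$ and $A,J,L\ge1$ with the following properties.
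\begin{enumerate}
\item There is a Markovian coupling $(x,y)\to(X,Y)$ such that, for all $x$ and $y$, the change $\Gamma=d(X,Y)-d(x,y)$ satisfies
\[
\E\,\Gamma\le-\kappa\,d(x,y),\qquad \E\max(\Gamma,0)\le A\kappa\,d(x,y),\qquad|\Gamma|\le J .
\]
\item There is a kernel $R$ with $\mu R=\mu$ and $R(x,z)\le e^{L\,d(x,y)}R(y,z)$ for all $x,y,z$.
\end{enumerate}
\end{condition}

For local chains, $R$ can be taken to be a geometric number of steps of $P$, with $L=O(\log n)$. See Lemma~\ref{lem:resolvent}.

\begin{theorem}\label{thm:contractive}
Assume Condition~\ref{cond:C}. Let $k=1+\lceil6AJL\rceil$ and $T=\lceil2\kappa^{-1}\ln(4kD)\rceil$. Then $Q=P^TR$ satisfies Condition~\ref{cond:H} for any $x_0$, and the coupling of length $T$ has $p\ge1/2$. Hence $\mu$ can be sampled perfectly with $O(kT)$ steps of the chain and of the coupling, and $O(k)$ calls to $R$, in expectation.
\end{theorem}

For the lower bound we use the following \emph{query model}. The chain is the random walk on a directed multigraph with out-degree $M$, whose vertex set $\Omega$ is an unknown subset of a known set $U$ of names. The algorithm is given $M$ and one state $x_0$. A query $(x,i)\in U\times[M]$ returns the $i$-th out-neighbor of $x$, or $\bot$ if $x\notin\Omega$. The slot $i$ plays the role of a random seed, so the algorithm may reuse randomness as CFTP does.

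\begin{theorem}[separation]\label{thm:lower}
Let $N$ be sufficiently large and let $g$ be an integer with $2\le g\le N^{1/6}$. There is a family of symmetric chains on $2N$ states, with $M=2Ng$ and uniform stationary distribution $\mu$, that has the following properties.
\begin{enumerate}
\item $|P^t(x,z)/\mu(z)-1|=(1-1/g)^t$ for all $x,z$ and all $t\ge1$.
\item Any algorithm whose output has law exactly $\mu$ on every chain of the family makes at least $(g\ln N)/30$ queries in expectation on one of them.
\end{enumerate}
\end{theorem}

These chains have absolute spectral gap $1/g$ and can be read completely with $\mathrm{poly}(N)$ queries. So the reduction of~\cite{GLMP} uses $O(g\log N)$ queries, which is optimal. Remark~\ref{rem:needH} shows that a coupling alone does not suffice either.

\subsection{Applications to specific systems}
Let $\mu$ be a distribution on $[q]^V$ with $|V|=n$. Write $\mu_v^x$ for the law of the spin at $v$ given that all other spins agree with $x$. Let $\rho(u,v)$ be the largest total variation distance between $\mu_v^x$ and $\mu_v^y$ over pairs $x,y$ that differ only at $u$.

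\begin{theorem}\label{thm:dobrushin}
Fix $\eps\in(0,1)$. Suppose that $\sum_v\rho(u,v)\le1-\eps$ for all $u$, and that $\mu_v^x(c)\ge\beta>0$ for all $v,x,c$. Given $\eps$, $\beta$ and an oracle for the distributions $\mu_v^x$, one can sample perfectly from $\mu$ with $O_\eps(n\log^2(n/\beta))$ oracle calls in expectation. If $\beta$ is a constant, $O_{\eps,\beta}(n\log n)$ calls suffice.
\end{theorem}

Every site may interact with every other, interactions may involve any number of sites, and the algorithm does not know $\rho$.

\begin{theorem}\label{thm:colorings}
Fix $\eps\in(0,1]$. Let $G$ have $n$ vertices and maximum degree $\Delta\ge2$, and let $q\le3\Delta$. A uniformly random proper $q$-coloring of $G$ can be sampled perfectly in expected time
\begin{enumerate}
\item $O_\eps(n\Delta\log^2n)$ if $q\ge(2+\eps)\Delta$;
\item $O_\eps(n\Delta\log^2n+n\Delta^3\log n)$ if $q\ge(11/6+\eps)\Delta$.
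\end{enumerate}
\end{theorem}

The assumption $q\le3\Delta$ only simplifies the bounds. For larger $q$ the proof of (1) gives time $O(nq\log^2(nq))$. The thresholds previously reached by CFTP are $3\Delta$~\cite{BC}, $(8/3+o(1))\Delta$~\cite{JSS} and $(2.5+o(1))\Delta$~\cite{DLYZ}. In the range of Theorem~\ref{thm:colorings}, the reduction of~\cite{GLMP} takes a number of steps quadratic in $n$.

\section{The algorithm}

A sample from $b_\omega$ or from $a_{\omega,y}$ costs one call to $Q$ and one call to $K_\omega$. All random choices below are independent, except that an invocation keeps its seed $\omega$ throughout.

\begin{algo}[$\Sample$]\label{alg:sample}\leavevmode
\begin{enumerate}
\item Draw a seed $\omega$ and $k+1$ samples from $b_\omega$.
\item If they are all equal, then with probability $1/6$ return their common value.
\item Let $y\gets\Sample()$.
\item Draw $z\sim a_{\omega,y}$ and run $\Reject(z)$ with $a=a_{\omega,y}$ and $b=b_\omega$. If it returns true, repeat this step. Otherwise return $z$.
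\end{enumerate}
\end{algo}

The subroutine $\Reject$ uses the following Bernoulli factory.

\begin{proposition}[{Huber~\cite[Theorem 1]{Hub16}}]\label{prop:huber}
Let $C>1$ and $\eta\in(0,1)$. There is an algorithm that, given independent tosses of a coin with unknown bias $r$ satisfying $Cr\le1-\eta$, simulates one toss of a coin with bias $Cr$. It uses at most $9.5\,C/\eta$ tosses in expectation.
\end{proposition}

\begin{algo}[$\Reject(z)$]\label{alg:reject}\leavevmode
\begin{enumerate}
\item Draw one sample from $b$. If it is not $z$, return false.
\item Draw $j\ge1$ with probability $\frac14(\frac34)^{j-1}$.
\item Apply Proposition~\ref{prop:huber}, with $C=4/3$ and $\eta=1/4$, to the coin $\Race(z)$, independently $j$ times. Return true if all $j$ results are heads, and false otherwise.
\end{enumerate}
One toss of $\Race(z)$ repeats the following round until it returns.
\begin{itemize}
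\item With probability $1/4$, draw $k$ samples from $b$, and return heads if all of them equal $z$.
\item With probability $1/2$, draw one sample from $a$, and return tails if it equals $z$.
\item With the remaining probability $1/4$, do nothing.
\end{itemize}
\end{algo}

\section{Correctness}

Condition~\ref{cond:H} is used only once. Applied to $f=K_\omega(\cdot,z)$, it gives
\begin{equation}\label{eq:dominate}
b_\omega(z)^k\le2\,a_{\omega,y}(z)\qquad\text{for all }\omega,y,z .
\end{equation}

\begin{lemma}\label{lem:reject}
Suppose that $a(z)>0$ and $b(z)^k\le2a(z)$. Then $\Reject(z)$ halts almost surely and returns true with probability $b(z)^{k+1}/(6a(z))$. In expectation it draws at most $1+O(k\,b(z)/a(z))$ samples.
\end{lemma}

\begin{proof}
A round of $\Race(z)$ returns heads with probability $b(z)^k/4$ and tails with probability $a(z)/2$. So $\Race(z)$ takes at most $2/a(z)$ rounds in expectation, and its bias is
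\[
r=\frac{b(z)^k}{b(z)^k+2a(z)}\le\frac12 .
\]
As $4r/3<3/4$, Proposition~\ref{prop:huber} applies. Steps 2 and 3 return true with probability
\[
\sum_{j\ge1}\frac14\Big(\frac34\Big)^{j-1}\Big(\frac{4r}3\Big)^j=\frac13\cdot\frac r{1-r}=\frac{b(z)^k}{6a(z)} .
\]
They are reached with probability $b(z)$, which gives the stated probability. Once reached, they toss $\Race(z)$ a bounded number of times in expectation. Each toss draws at most $2k/a(z)$ samples in expectation, so Wald's identity gives the bound on the cost.
\end{proof}

\subsection{Termination}
Put
\[
m_\omega(z)=\tfrac16\,b_\omega(z)^{k+1},\qquad s_\omega=\sum_zm_\omega(z)\le\tfrac16 .
\]
Given $\omega$, step 2 of $\Sample$ returns $z$ with probability $m_\omega(z)$. So every invocation returns in step 2 with probability $\E s_\omega=p/6$, independently of the earlier ones. The number of invocations is therefore geometric with mean $6/p$.

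Given $\omega$ and $y$, Lemma~\ref{lem:reject} and~\eqref{eq:dominate} show that a trial in step 4 returns $z$ with probability $a_{\omega,y}(z)-m_\omega(z)$. This also holds when $a_{\omega,y}(z)=0$, because then $m_\omega(z)=0$. A trial thus succeeds with probability $1-s_\omega\ge5/6$. Hence $\Sample$ halts almost surely.

\subsection{The law of the output}
Let $\pi$ be the law of the output. The recursive call uses fresh randomness. So given $\omega$ and given that step 3 is reached, $y$ has law $\pi$. Step 4 then returns $z$ with probability $(a_{\omega,y}(z)-m_\omega(z))/(1-s_\omega)$. Therefore
\[
\pi(z)=\E\Big[m_\omega(z)+(1-s_\omega)\sum_y\pi(y)\,\frac{a_{\omega,y}(z)-m_\omega(z)}{1-s_\omega}\Big]=\sum_y\pi(y)\,\E\,a_{\omega,y}(z).
\]
That is, $\pi H=\pi$ for the kernel $H=Q\,\E[K_\omega]$. We also have $\mu H=\mu$.

By~\eqref{eq:dominate}, every row of $H$ dominates the vector $\E m_\omega$, which has mass $p/6$. Subtracting this vector from every row does not change $(\pi-\mu)H$. Hence
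\[
\|\pi-\mu\|_1=\|(\pi-\mu)H\|_1\le(1-p/6)\,\|\pi-\mu\|_1 ,
\]
and $\pi=\mu$.

\section{Efficiency}

We bound the work of one invocation of $\Sample$, excluding its recursive call. Fix $\omega$ and $y$, and write $a=a_{\omega,y}$ and $b=b_\omega$. Step 1 draws $k+1$ samples. By Lemma~\ref{lem:reject}, the expected number of samples in one trial of step 4 is at most
\[
1+\sum_{z:\,a(z)>0}a(z)\Big(1+O\Big(\frac{k\,b(z)}{a(z)}\Big)\Big)=O(k).
\]
There are at most $6/5$ trials in expectation. So step 4 draws $O(k)$ samples in expectation, uniformly in $\omega$ and $y$. Whether an invocation takes place depends only on steps 1 and 2 of the earlier invocations. Summing over invocations gives $O(k/p)$ calls in total.

For the running time, let $c_b(\omega)$ and $c_a(\omega,y)$ be the expected times to draw one sample from $b_\omega$ and from $a_{\omega,y}$. Each draw is independent of the decision to make it. So given $\omega$ and $y$, step 4 takes expected time $O(k)\cdot(\tau+c_b(\omega)+c_a(\omega,y))$, and step 1 obeys a bound of the same form. We bound the probability of reaching step 4 by one, and then average over $\omega$ and an independent $y\sim\mu$. The state passed to $K_\omega$ in a single draw is then independent of $\omega$, so $\E c_b$ and $\E c_a$ are at most $2\tau$. One invocation thus costs $O(k\tau)$. This completes the proof of Theorem~\ref{thm:main}.

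\section{Analysis of contractive couplings}

\subsection{From contraction to the Harnack condition}
Assume Condition~\ref{cond:C}. Let $(X_t,Y_t)$ be the coupled chain, started from any pair, and let $d_t=d(X_t,Y_t)$.

\begin{lemma}\label{lem:moment}
For $0\le\theta\le1/(6AJ)$ and all $t$, we have $\E\,e^{\theta d_t}\le\exp\big(\theta(1-\kappa/2)^tD\big)$.
\end{lemma}

\begin{proof}
Consider one step from a pair at distance $d$, and let $\lambda=-\E\Gamma\ge\kappa d$. Then
\[
\E\,\Gamma^2\le J\,\E|\Gamma|=J\big(2\,\E\max(\Gamma,0)+\lambda\big)\le3AJ\lambda .
\]
Since $e^s\le1+s+s^2$ for $|s|\le1$,
\[
\E\,e^{\theta\Gamma}\le1-\theta\lambda+3AJ\theta^2\lambda\le1-\theta\lambda/2\le e^{-\theta\kappa d/2}.
\]
Hence $\E\,e^{\theta d_t}\le\E\,e^{\theta(1-\kappa/2)d_{t-1}}$. The new exponent is again in the allowed range, so we may iterate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contractive}]
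Let $f\colon\Omega\to[0,1]$ and $u=Rf$. Then $0\le u\le1$ and $u(x)\le e^{Ld(x,y)}u(y)$ for all $x,y$. Start the coupling from $(x_0,y)$. By $u\le u^{1/k}$ and H\"older's inequality,
\[
Qf(x_0)=\E\,u(X_T)\le\E\big[u(Y_T)^{1/k}e^{Ld_T/k}\big]\le\big(Qf(y)\big)^{1/k}\big(\E\,e^{Ld_T/(k-1)}\big)^{(k-1)/k}.
\]
Lemma~\ref{lem:moment} applies with $\theta=L/(k-1)$, and $(1-\kappa/2)^T\le1/(4kD)$. So
\[
\big(Qf(x_0)\big)^k\le Qf(y)\exp\big(L(1-\kappa/2)^TD\big)\le e^{1/4}\,Qf(y).
\]
This is Condition~\ref{cond:H}. Also $\Pr[X_T\ne Y_T]\le\E d_T\le(1-\kappa)^TD\le1/(4k)$, so $p\ge1/2$ by~\eqref{eq:union}. Now apply Theorem~\ref{thm:main}.
\end{proof}

The second part of Condition~\ref{cond:C} is easy to meet.

\begin{lemma}\label{lem:resolvent}
Suppose that any state $y$ can reach any state $x$ by at most $\ell\,d(x,y)$ transitions of $P$, each of probability at least $\alpha$. Then $R=\sum_{s\ge0}2^{-s-1}P^s$ satisfies Condition~\ref{cond:C}(2) with $L=\ell\ln(2/\alpha)$. A call to $R$ takes one step of $P$ in expectation.
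\end{lemma}

\begin{proof}
Since $R=(I+PR)/2$, we have $R(y,z)\ge\frac12P(y,y')R(y',z)$ for all $y'$. Apply this along the path from $y$ to $x$.
\end{proof}

In the rest of this section $d$ is the Hamming distance and $D=n$.

\subsection{Dobrushin's condition}
\begin{proof}[Proof of Theorem~\ref{thm:dobrushin}]
Let $P$ be the Gibbs sampler, which picks a uniform site $v$ and redraws its spin from $\mu_v^x$. Suppose that the first copy sets $v$ to $c$. The second copy does the same with probability $\min\{1,\mu_v^y(c)/\mu_v^x(c)\}$. Otherwise it draws the spin at $v$ with probabilities proportional to $\max(\mu_v^y-\mu_v^x,0)$.

The new spins differ with probability $\delta_v=d_{\mathrm{TV}}(\mu_v^x,\mu_v^y)$, and $\sum_v\delta_v\le(1-\eps)d(x,y)$ by the triangle inequality. Hence $\E\Gamma\le-\eps\,d(x,y)/n$ and $\E\max(\Gamma,0)\le d(x,y)/n$. We take $\kappa=\eps/n$, $A=1/\eps$ and $J=1$. Lemma~\ref{lem:resolvent} gives $L=\ln(2n/\beta)$, and Theorem~\ref{thm:contractive} yields the first bound.

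For the second bound, let $R$ update all sites once in a fixed order. Then
\[
\frac{R(x,z)}{R(y,z)}=\prod_v\frac{\mu_v^{(z_{\le v},\,x_{>v})}(z_v)}{\mu_v^{(z_{\le v},\,y_{>v})}(z_v)}\le\prod_v\Big(1+\frac1\beta\sum_{u:\,x_u\ne y_u}\rho(u,v)\Big)\le e^{d(x,y)/\beta}.
\]
So we can take $L=1/\beta$. Then $k=O_{\eps,\beta}(1)$, and a call to $R$ costs $n$ oracle calls.
\end{proof}

\subsection{Colorings: the Gibbs sampler}
Let $\Omega$ be the set of proper colorings, and let $x_0$ be a greedy coloring. The hypotheses of Theorem~\ref{thm:colorings} imply $q\ge\Delta+2$. The next lemma follows an argument of Cambie, Cames van Batenburg and Cranston~\cite{CCC}.

\begin{lemma}\label{lem:recolor}
If $q\ge\Delta+2$, any $y\in\Omega$ can be turned into any $x\in\Omega$ by at most $2d(x,y)$ single-vertex recolorings that keep the coloring proper.
\end{lemma}

\begin{proof}
Let $W\ne\emptyset$ be the set where $x$ and $y$ differ. By averaging, some color $c$ appears on $j\ge1$ vertices of $W$ in $x$ and on at most $j$ vertices of $W$ in $y$. First give each of the latter vertices another available color. Now every vertex of color $c$ also has color $c$ in $x$. So we can give color $c$ to the former $j$ vertices. This takes at most $2j$ moves and reduces the distance to $x$ by at least $j$. Repeat.
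\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:colorings}(1)]
Use the Gibbs sampler with the coupling above. If $j$ neighbors of $v$ have different colors in $x$ and $y$, then $\delta_v\le j/(q-\Delta)$. So $\sum_v\delta_v\le d(x,y)/(1+\eps)$, and we can take $\kappa=\eps/(2n)$, $A=2/\eps$ and $J=1$. Lemmas~\ref{lem:resolvent} and~\ref{lem:recolor} give $L=2\ln(2nq)$. Hence $k=O_\eps(\log n)$ and $T=O_\eps(n\log n)$. A coupled step takes time $O(q)=O(\Delta)$.
\end{proof}

\subsection{Colorings: the flip dynamics}
Vigoda's coupling is defined only for colorings that differ at one vertex. We have to extend it to all pairs in a way that can be simulated quickly. Improper colorings $x\in[q]^V$ appear as intermediate points.

For distinct colors $c,c'$, let $G_x(c,c')$ be the graph on the vertices of color $c$ or $c'$, whose edges are the edges of $G$ with one end of each color. A \emph{flip} is a pair $m=(S,\{c,c'\})$. It is \emph{valid} in $x$ if $S$ is a component of $G_x(c,c')$ and $|S|\le6$. In that case $x^m$ is obtained by exchanging $c$ and $c'$ on $S$. We write $m=0$ for doing nothing. Put $\varphi(m)=\varphi_{|S|}$, where
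\[
(\varphi_1,\dots,\varphi_6)=\big(1,\tfrac{13}{42},\tfrac16,\tfrac2{21},\tfrac1{21},\tfrac1{84}\big).
\]
The \emph{flip dynamics} picks a vertex $v$ and a color $c$ uniformly. If $c\ne x_v$ and the component $S$ of $v$ in $G_x(x_v,c)$ has at most six vertices, it flips $S$ with probability $\varphi_{|S|}/|S|$. Each valid flip $m$ is thus performed with probability $\varphi(m)/(nq)$, and a step takes time $O(\Delta)$. The chain maps $\Omega$ to itself and is symmetric there.

\begin{proposition}[Vigoda~\cite{Vig}; see also~\cite{CDMPP}]\label{prop:vigoda}
Let $q>11\Delta/6$, and let $x,y\in[q]^V$ differ at exactly one vertex. Then one step of the flip dynamics from $x$ and one from $y$ can be coupled so that the expected distance is at most $1-(q-11\Delta/6)/(nq)$.
\end{proposition}

Let $x$ and $y$ differ only at $w$. Call a flip \emph{shared} if it is valid in both and does not contain $w$. The other flips valid in $x$ are \emph{special} for $x$, and likewise for $y$. A flip $(S,\{c,c'\})$ valid in $x$ is special exactly in the following cases:
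\begin{equation}\label{eq:special}
w\in S,\qquad\text{or}\qquad w\text{ has a neighbor }u\in S\text{ with }\{x_u,y_w\}=\{c,c'\}.
\end{equation}
So each side has at most $q+\Delta\le2q$ special flips.

\begin{lemma}\label{lem:plan}
In time $O(\Delta^3)$ one can compute weights $\pi(m,m')\ge0$ with the following properties. The index $m$ is $0$ or special for $x$, the index $m'$ is $0$ or special for $y$, and $(m,m')\ne(0,0)$. The row of each $m\neq0$ sums to $\varphi(m)$, the column of each $m'\neq0$ sums to $\varphi(m')$, and
\begin{equation}\label{eq:plan}
\sum_{m,m'}\pi(m,m')\big(d(x^m,y^{m'})-1\big)\le-(q-11\Delta/6).
\end{equation}
\end{lemma}

\begin{proof}
Distinct valid flips give distinct colorings. So Proposition~\ref{prop:vigoda} is a coupling of flips. Multiply its probabilities by $nq$ and replace every shared flip by $0$. The row and column sums are then as required. We check that no distance increases.

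A pair $(m,m)$ with $m$ shared has distance $1$, as does $(0,0)$. Suppose next that $m'$ is shared and $m\ne m'$. At $w$ the colorings $y^{m'}$ and $y$ agree. At a vertex $u\ne w$, the colorings $x^m$ and $y$ differ only if $m$ contains $u$. In that case $x^m_u\ne x^{m'}_u=y^{m'}_u$, because a flip valid in $x$ is determined by one of its vertices and the new color of that vertex. Hence $d(x^m,y)\le d(x^m,y^{m'})$. The case where $m$ is shared is symmetric. So suitable weights exist.

To compute them, list the special flips in time $O(q\Delta)$. Split each flip $m$ into $84\varphi(m)$ units of weight $1/84$. Minimizing the left side of~\eqref{eq:plan} is a weighted bipartite matching problem on $O(q)$ units, where unmatched units are paired with $0$. It has an integral optimum, which the Hungarian method finds in time $O(q^3)=O(\Delta^3)$.
\end{proof}

We break ties deterministically, so that $\pi$ is a function of the pair $(x,y)$.

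\begin{proof}[Proof of Theorem~\ref{thm:colorings}(2)]
Let $P$ be the lazy chain that takes a step of the flip dynamics with probability $1/2$.

\emph{Threads.} Let $x,y\in\Omega$ differ at $w_1<\dots<w_h$. Let $z^i$ agree with $y$ on $w_1,\dots,w_i$ and with $x$ elsewhere, so that $z^0=x$ and $z^h=y$. Let $\pi_i$ be the weights of Lemma~\ref{lem:plan} for $(z^{i-1},z^i)$, extended by $\pi_i(m,m)=\varphi(m)$ for every shared flip $m$.

To \emph{trace forward} a flip $m_i$ valid in $z^i$, choose $m_j$ for $j=i+1,\dots,h$ in turn, with probability $\pi_j(m_{j-1},m_j)/\varphi(m_{j-1})$. Once an entry is $0$, all later entries are $0$. Tracing backward is defined symmetrically.

A \emph{thread} is a sequence $(m_0,\dots,m_h)$ obtained by tracing some flip $m_i$ in both directions. Its weight is $\varphi(m_i)$ times the probability that tracing $m_i$ produces it. The weight does not depend on which nonzero entry we start from, since moving the start from $i-1$ to $i$ replaces $\varphi(m_{i-1})\cdot\pi_i/\varphi(m_{i-1})$ by $\varphi(m_i)\cdot\pi_i/\varphi(m_i)$. So the threads with $m_i=m\ne0$ have total weight $\varphi(m)$. The threads with $(m_{i-1},m_i)=(m,m')\ne(0,0)$ have total weight $\pi_i(m,m')$.

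\emph{The coupling.} There are two cases, each of probability $1/2$.
\begin{itemize}
\item The first copy takes a step of the flip dynamics. If it performs a flip $m_0$, trace it forward and apply $m_h$ to $y$. Otherwise $y$ is unchanged.
\item The first copy stays put. Propose a step of the flip dynamics from $y$. If it is a flip $m_h$, trace it backward, and apply it only if $m_0=0$.
\end{itemize}
A thread with $(m_0,m_h)\ne(0,0)$ is carried out with probability equal to its weight divided by $2nq$. So the second copy performs each valid flip $m$ with probability $\varphi(m)/(2nq)$, and this is a Markovian coupling of $P$.

\emph{Contraction.} For every thread, the triangle inequality gives
\[
d(x^{m_0},y^{m_h})-h\le\sum_{i=1}^h\Big(d\big((z^{i-1})^{m_{i-1}},(z^i)^{m_i}\big)-1\Big).
\]
Sum this over all threads with their weights. On the left, the threads with $m_0=m_h=0$ contribute nothing, so the sum is $2nq\,\E\Gamma$. On the right, shared flips and pairs $(0,0)$ contribute nothing, so by~\eqref{eq:plan} the sum is at most $-h(q-11\Delta/6)$. We can therefore take $\kappa=\eps/(6n)$.

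A forward trace visits a given flip $m$ of $z^i$ with probability at most $\varphi(m)/(2nq)$, and so does a backward trace. Each pair $(z^{i-1},z^i)$ has at most $2q$ special flips on each side. Call it a \emph{special event} when a trace has to continue from a flip that is special for the next pair in its direction. The expected number of special events in one step is at most $2h/n$.

If there is no special event, then either nothing moves or both copies perform the same flip away from $w_1,\dots,w_h$. In both cases $\Gamma=0$. Always $|\Gamma|\le12$. So we can take $J=12$ and $A=144/\eps$. Lemmas~\ref{lem:resolvent} and~\ref{lem:recolor} give $L=2\ln(4nq)$. Thus $k=O_\eps(\log n)$ and $T=O_\eps(n\log n)$.

\emph{Running time.} The colorings $z^i$ need not be stored, since $z^i_u$ is $y_u$ for $u\le w_i$ and $x_u$ otherwise. A flip does not change while it is shared. By~\eqref{eq:special}, the next pair for which it is special can be found by scanning its vertices and their neighbors, in time $O(\Delta)$. So a coupled step costs $O(\Delta)$, plus $O(\Delta^3)$ for each special event.

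From any starting pair, the expected number of special events in the whole run is at most $\sum_t2\,\E d_t/n\le2/\kappa$. Hence we can take $\tau=O_\eps(n\Delta\log n+n\Delta^3)$ in Theorem~\ref{thm:main}, and the total expected time is $O(k\tau)$.
\end{proof}

\section{A lower bound without coupling}

The hard chains have two hidden halves. The side of the current state is positively correlated with the side of $x_0$, and an algorithm that sees no state twice has no way to cancel this correlation.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Put $\gamma=1/g$. Let $\Omega=\Omega_+\cup\Omega_-$ with $|\Omega_+|=|\Omega_-|=N$ and $x_0\in\Omega_+$. Every state has $2g-1$ slots leading to each state in its own half, and one slot leading to each state in the other half.

Let $\Pi$ be the kernel that resamples uniformly from $\Omega$, and let $\Pi'$ resample uniformly from the current half. Then $P=(1-\gamma)\Pi'+\gamma\Pi$. So $P^t=\Pi+(1-\gamma)^t(\Pi'-\Pi)$ for $t\ge1$, which proves (1).

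The family consists of all ways to name the states by distinct elements of a set $U$ of size $4N^2$, and to order the slots of each state. Choose a member uniformly at random. We may assume that the algorithm never repeats a query. At the cost of one more query, we may assume that it queries its output. Let $\bar t$ be its expected number of queries after these changes, averaged over the family. We may assume $\bar t\le g\ln N$. Let $m=\lceil N^{1/3}\rceil$, so that $2\bar t\le m$.

\emph{An ideal experiment.} We maintain a rooted tree of names with signs. Initially it consists of $x_0$, with sign $+$. A query at a name outside the tree returns $\bot$. A query at a name $x$ in the tree returns a uniformly random name that has not been mentioned before. This name becomes a child of $x$. It gets the sign of $x$ with probability $1-\gamma/2$, and the opposite sign otherwise. In the real experiment, the sign of a state is the sign of its half.

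We couple the two experiments query by query. Suppose that they have agreed so far, on fewer than $m$ queries.
\begin{itemize}
\item An unmentioned name belongs to $\Omega$ with probability at most $2N/(|U|-2m-1)\le1/N$.
\item The content of an unread slot of a known state $x$ is within total variation distance $m/M$ of $P(x,\cdot)$. A sample from $P(x,\cdot)$ has the sign of $x$ with probability $1-\gamma/2$, and it is a known state with probability at most $m/N$. If it is a new state, its name is uniform among the unmentioned names.
\end{itemize}
So the queries, answers and signs agree through the first $m$ queries with probability $1-O(m^2/N)$.

\emph{The bias.} In either experiment, let $Z$ be the sign of the output if the algorithm halts within $m$ queries and outputs a name that has a sign. Otherwise let $Z=0$.

In the real experiment the sign of the output has mean exactly zero. So $\E_{\rm real}Z\le\bar t/m$ by Markov's inequality.

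In the ideal experiment the answers do not depend on the signs. Given everything that the algorithm sees, a name at depth $j$ has expected sign $(1-\gamma)^j>0$, and $j$ is at most the number of queries. The real run halts within $2\bar t$ queries with probability at least $1/2$. So with probability at least $1/2-O(m^2/N)\ge1/3$, the ideal run halts within $2\bar t$ queries and outputs a name in the tree. Therefore
\[
\tfrac13(1-\gamma)^{2\bar t}\le\E_{\rm ideal}Z\le\frac{\bar t}m+O\Big(\frac{m^2}N\Big)\le\tfrac13N^{-1/7}
\]
for large $N$. Since $1-\gamma\ge e^{-2\gamma}$, this gives $\bar t\ge(g\ln N)/28$. Removing the extra query leaves at least $(g\ln N)/30$.
\end{proof}

\begin{remark}\label{rem:needH}
Condition~\ref{cond:H} cannot be dropped either. Take two states $x_0,x_1$ and an even number $M$ of slots. Choose at random $M/2$ slots that do nothing and one slot that leads to $x_0$ from both states, and let the others lead to $x_1$ from both states. Two copies that use the same random slot meet with probability $1/2$ in each step, and $\mu(x_0)=2/M$.

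Give $x_1$ a random name from a set of size at least $M$. For $s\le M/4$, the answers to the first $s$ queries are those of the one-state chain on $\{x_0\}$ with probability at least $4^{-s}/2$. Suppose that an algorithm is exact on all these chains, and halts on the one-state chain within $s$ queries with probability at least $1/2$. Then $4^{-s}/4\le2/M$, so $s=\Omega(\log M)$. Thus a coupling alone does not remove the factor $\log(1/\mu_{\min})$.
\end{remark}

\begin{thebibliography}{99}
\small
\bibitem{AJ} K.~Anand and M.~Jerrum. Perfect sampling in infinite spin systems via strong spatial mixing. \emph{SIAM J. Comput.} 51, 2022.
\bibitem{ATW} M.~Arnaudon, A.~Thalmaier and F.-Y.~Wang. Harnack inequality and heat kernel estimates on manifolds with curvature unbounded below. \emph{Bull. Sci. Math.} 130, 2006.
\bibitem{AGT} S.~Asmussen, P.~Glynn and H.~Thorisson. Stationarity detection in the initial transient problem. \emph{ACM Trans. Model. Comput. Simul.} 2, 1992.
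\bibitem{BC} S.~Bhandari and S.~Chakraborty. Improved bounds for perfect sampling of $k$-colorings in graphs. \emph{STOC}, 2020.
\bibitem{BD} R.~Bubley and M.~Dyer. Path coupling: a technique for proving rapid mixing in Markov chains. \emph{FOCS}, 1997.
\bibitem{CCC} S.~Cambie, W.~Cames van Batenburg and D.~Cranston. Optimally reconfiguring list and correspondence colourings. \emph{European J. Combin.} 115, 2024.
\bibitem{CV} C.~Carlson and E.~Vigoda. Flip dynamics for sampling colorings: improving $(11/6-\eps)$ using a simple metric. \emph{SODA}, 2025.
\bibitem{CDMPP} S.~Chen, M.~Delcourt, A.~Moitra, G.~Perarnau and L.~Postle. Improved bounds for randomly sampling colorings via linear programming. \emph{SODA}, 2019. arXiv:1810.12980.
\bibitem{DSC} P.~Diaconis and L.~Saloff-Coste. Logarithmic Sobolev inequalities for finite Markov chains. \emph{Ann. Appl. Probab.} 6, 1996.
\bibitem{DLYZ} T.~Ding, H.~Liu, Y.~Yin and C.~Zhou. Tight bounds for sampling $q$-colorings via coupling from the past. arXiv:2511.04982, 2025.
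\bibitem{DHKN} S.~Dughmi, J.~Hartline, R.~Kleinberg and R.~Niazadeh. Bernoulli factories and black-box reductions in mechanism design. \emph{J. ACM} 68, 2021.
\bibitem{FGY} W.~Feng, H.~Guo and Y.~Yin. Perfect sampling from spatial mixing. \emph{Random Structures Algorithms} 61, 2022. arXiv:1907.06033.
\bibitem{GR} P.~Glynn and C.-H.~Rhee. Exact estimation for Markov chain equilibrium expectations. \emph{J. Appl. Probab.} 51A, 2014.
\bibitem{GLMP} A.~G\"obel, J.~Liu, P.~Manurangsi and M.~Pappik. Perfect sampling from rapidly mixing Markov chains. arXiv:2410.00882, 2024.
\bibitem{Haj} B.~Hajek. Hitting-time and occupation-time bounds implied by drift analysis with applications. \emph{Adv. Appl. Probab.} 14, 1982.
\bibitem{Hub04} M.~Huber. Perfect sampling using bounding chains. \emph{Ann. Appl. Probab.} 14, 2004.
\bibitem{Hub16} M.~Huber. Nearly optimal Bernoulli factories for linear functions. \emph{Combin. Probab. Comput.} 25, 2016.
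\bibitem{JOA} P.~Jacob, J.~O'Leary and Y.~Atchad\'e. Unbiased Markov chain Monte Carlo methods with couplings. \emph{J. R. Stat. Soc. Ser. B} 82, 2020.
\bibitem{JSS} V.~Jain, A.~Sah and M.~Sawhney. Perfectly sampling $k\ge(8/3+o(1))\Delta$-colorings in graphs. \emph{STOC}, 2021.
\bibitem{Jer} M.~Jerrum. A very simple algorithm for estimating the number of $k$-colorings of a low-degree graph. \emph{Random Structures Algorithms} 7, 1995.
\bibitem{JVV} M.~Jerrum, L.~Valiant and V.~Vazirani. Random generation of combinatorial structures from a uniform distribution. \emph{Theoret. Comput. Sci.} 43, 1986.
\bibitem{KO} M.~Keane and G.~O'Brien. A Bernoulli factory. \emph{ACM Trans. Model. Comput. Simul.} 4, 1994.
\bibitem{LDL} A.~Lee, A.~Doucet and K.~\L atuszy\'nski. Perfect simulation using atomic regeneration with application to sequential Monte Carlo. arXiv:1407.5770, 2014.
\bibitem{MG} D.~Murdoch and P.~Green. Exact sampling from a continuous state space. \emph{Scand. J. Statist.} 25, 1998.
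\bibitem{PW} J.~Propp and D.~Wilson. Exact sampling with coupled Markov chains and applications to statistical mechanics. \emph{Random Structures Algorithms} 9, 1996.
\bibitem{Vig} E.~Vigoda. Improved bounds for sampling colorings. \emph{J. Math. Phys.} 41, 2000.
\bibitem{Wang} F.-Y.~Wang. Logarithmic Sobolev inequalities on noncompact Riemannian manifolds. \emph{Probab. Theory Related Fields} 109, 1997.
\bibitem{Yang} X.~Yang. Glauber dynamics for sampling colorings: rapid mixing above $(1+1/\mathrm e)\Delta$ via hidden hard-core models. arXiv:2611.04699, 2026.
\bibitem{Zhou} C.~Zhou. Pointwise subexponential growth and near-diffusive displacement on bounded-degree graphs with non-negative Ollivier--Ricci curvature. arXiv:2607.27162, 2026.
\end{thebibliography}

\end{document}
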